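\documentclass[a4paper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{latexsym}
\usepackage{theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\qed}{\hfill $\Box$ \par\medskip}
\title{\bf Automorphism Groups of Rational Surfaces \\
with Pseudo-Effective Anticanonical Class}
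\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that if a complex rational surface has pseudo-effective
anticanonical class, then its automorphism group has a finitely presented
group of components, and the surface has only finitely many real forms.
The necessary automorphisms are constructed from restriction data, which
describe a sequence of blowups by line bundles on an anticanonical curve,
possibly nonreduced. The same method proves the cone conjecture for all
normal projective surfaces with torsion canonical class, with no assumption
on their singularities.
\end{abstract}

\section{Introduction} \label{sec:intro}

This paper concerns two finiteness questions about a smooth complex
projective variety $X$: whether the group $\Aut(X)/\Aut^0(X)$ is finitely
generated, and whether $X$ has only finitely many real forms.
Lesieutre \cite{Le} showed that both answers can be negative, and Dinh and
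Oguiso \cite{DO} did so with blowups of K3 surfaces. Rational surfaces were
the last case to be decided. Dinh, Oguiso and Yu \cite{DOY} found one with
infinitely many real forms, and very recently Dinh, Oguiso, Yu and Zhou
\cite{DOYZ} found one whose automorphism group is discrete and not finitely
generated. The problem is now to decide for which rational surfaces
finiteness does hold.

When the group is large, the known positive results require an effective
$\Q$-divisor $\Delta \equiv -K_X$ with mild singularities. If $(X,\Delta)$ is
Kawamata log terminal (klt), Totaro \cite{T} proved the Morrison--Kawamata
cone conjecture, which implies finite generation, and Benzerga \cite{B}
deduced the finiteness of real forms. If $\Delta$ is a cycle of rational
curves, there is a Torelli theorem \cite{Lo1,GHK}, and Li \cite{Li} proved a
cone theorem for the automorphism group when the period point is trivial.
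All these pairs are log canonical. However, a cuspidal cubic, which underlies
the automorphisms of positive entropy in \cite{M,U}, is not log canonical,
and a general anticanonical divisor need not even be reduced. To our
knowledge, both questions have remained open for rational surfaces with
$|-K_X| \neq \emptyset$. We settle them under a weaker, purely numerical
hypothesis.

\begin{theorem} \label{thm:main0}
Let $X$ be a smooth complex projective rational surface such that $-K_X$ is
pseudo-effective. Then $\Aut(X)/\Aut^0(X)$ is finitely presented and has
finitely many conjugacy classes of finite subgroups. Moreover, $X$ has only
finitely many real forms.
\end{theorem}

By \cite{DOY,DOYZ}, the hypothesis cannot be omitted. The theorem does not
come from a fundamental domain for the nef cone of $X$, because beyond the
klt case there may be no polyhedral one. For instance, the blowup of $\PP^2$
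at nine very general points has infinitely many $(-1)$-curves and no
nontrivial automorphism (see \cite{T}). What survives is a cone theorem for
the line bundles that are trivial along the bad singularities. On a normal
projective surface $Z$, let $N^1(Z)_\R$ be the space of $\R$-Cartier divisors
modulo numerical equivalence, and let $\Nef^+(Z)$ be the convex cone spanned
by the classes of nef Cartier divisors.

\begin{theorem} \label{thm:main1}
Let $Z$ be a normal complex projective surface with $\ell K_Z \sim 0$ for
some $\ell \ge 1$. Then the action of $\Aut(Z)$ on $\Nef^+(Z)$ has a rational
polyhedral fundamental domain.
\end{theorem}

For klt surfaces this is contained in Totaro's theorem. Here the
singularities of $Z$ are arbitrary.

Our method is related to the work of Uehara \cite{U}, who proved that the
logarithm of the spectral radius of any element of the Weyl groups $W_N$ is
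the entropy of a rational surface automorphism. Following McMullen \cite{M},
he reads a configuration of points on a cuspidal cubic from an eigenvector,
so that a linear relation on the cubic produces an automorphism of the
blowup. He allows the points to be infinitely near, and he replaces a
condition on infinitely many roots by a finite one. We use a similar linear relation
on a fixed surface, with an arbitrary anticanonical curve in place of the
cubic, in order to produce enough automorphisms to control the whole group.
This leads to the following definitions.

\begin{definition} \label{def:marking}
A {\sl marking} $\mm$ of a smooth projective rational surface $Y$ is a
sequence
\[
Y=Y_r \longrightarrow Y_{r-1} \longrightarrow \cdots \longrightarrow Y_0
\longrightarrow \PP^1,
\]
where $Y_0 \to \PP^1$ is a ruling of a Hirzebruch surface $\mathbb{F}_n$ and
$Y_i \to Y_{i-1}$ is the blowup of a point $p_i$. Let $f$, $\sigma$ and $e_i$
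be the total transforms on $Y$ of a fiber, of a section with $\sigma^2=-n$,
and of the exceptional curve over $p_i$. Put $s:=\sigma+\lceil n/2 \rceil f$.
We call $f$ the {\sl fiber class}, $(s,f,e_1,\dots,e_r)$ the {\sl basis}, and
$\varepsilon:=s^2 \in \{0,1\}$ the {\sl parity} of $\mm$.
\end{definition}

\begin{definition} \label{def:data}
An {\sl anticanonical pair} $(Y,D)$ consists of a smooth projective rational
surface $Y$ and a divisor $D \in |-K_Y|$, regarded as a closed subscheme. Let
$\rho : \Pic(Y) \to \Pic(D)$ be the restriction. The {\sl restriction data}
of a marking is the tuple
\[
\bigl( \varepsilon \,;\, \rho(s), \rho(f), \rho(e_1), \dots, \rho(e_r) \bigr).
\]
\end{definition}

We will see that two markings with the same restriction data differ by an
automorphism. A pair may have infinitely many restriction data, but finitely
many suffice to describe the nef classes in $\ker \rho$. To state the
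consequence, for a subspace $M \subset \Pic(Y)_\R$ we put
\[
\Gamma_M := \{ g \in \Aut(Y) \, | \, g(D)=D, \ g|_D=\id_D, \
g^*=\id \text{ on } M^{\perp} \}.
\]

\begin{theorem} \label{thm:main2}
Let $(Y,D)$ be an anticanonical pair over an algebraically closed field.
Let $M \subset \Pic(Y)_\R$ be a subspace that is spanned by elements of
$\ker \rho$ and contains a nef class of positive square. Then there are
finitely many rational polyhedral cones in $\Nef(Y) \cap M$ whose translates
under $\Gamma_M$ cover all nef classes of positive square in $M$.
\end{theorem}

Theorems \ref{thm:main0} and \ref{thm:main1} follow by applying Theorem
\ref{thm:main2} to a cyclic cover. Totaro's theorem treats the case where the
$2$-form on this cover is holomorphic, and Theorem \ref{thm:main2} treats the
essential case where it has poles. Our arguments also give results in
positive characteristic.

\begin{theorem} \label{thm:main3}
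Let $X$ be a smooth projective rational surface over an algebraically closed
field $k$.
\begin{enumerate}
\item If $|-K_X| \neq \emptyset$, then $\Aut(X)/\Aut^0(X)$ is finitely
presented.
\item If $k=\overline{\mathbb{F}}_p$, then $\Aut(X)/\Aut^0(X)$ is finitely
generated, with no assumption on $K_X$.
\end{enumerate}
\end{theorem}

The surface in \cite{DOYZ} depends on a transcendental parameter, and
Question 1.2 of that paper asks for an example over $\overline{\Q}$. We do
not answer this question. Theorem \ref{thm:main0} shows that $-K_X$ cannot be
pseudo-effective in such an example, and Theorem \ref{thm:main3} shows that
there is no example over $\overline{\mathbb{F}}_p$. For surfaces birational
to K3 surfaces in odd characteristic, the analogue of the last statement is
due to Oguiso \cite{O}.

Several of our tools have earlier sources. For reduced curves, the recovery
of a surface from the map $\rho$ goes back to Looijenga \cite{Lo1} and
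Harbourne \cite{H} (see also \cite{M,GHK}). Nonreduced anticanonical curves,
markings over Hirzebruch surfaces and the Noether-type reduction of nef
classes are treated by Rains \cite{R}. Proposition \ref{pro:auto} and Lemma
\ref{lem:reduce} belong to this circle of ideas, and we prove them in the form
that we need. The passage from a Torelli theorem to a fundamental domain is
modeled on Sterk's work on K3 surfaces \cite{S}. The new steps are the
finiteness of restriction data (Proposition \ref{pro:finite}), which takes the
place of the arithmetic group in that argument, and the descent from the
cyclic cover (Proposition \ref{pro:descent}).

The plan of the paper is the following. Section \ref{sec:pre} collects facts
on Lorentz lattices and cones. In Section \ref{sec:const} we construct
automorphisms from restriction data, and in Section \ref{sec:data} we prove
Theorem \ref{thm:main2}. The other theorems are proved in Section
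\ref{sec:group}, except that the proof of Proposition \ref{pro:descent} is
postponed to Section \ref{sec:proof}.

\begin{remark} \label{rem:notation}
The following conventions are used throughout.
\begin{enumerate}
\item A subspace is {\sl rational} if it is spanned by integral classes. A
cone is {\sl rational polyhedral} if it is spanned by finitely many integral
classes.
\item For a group $G$ of automorphisms of a rational surface $X$, we denote
by $G^*$ its image in $O(\Pic(X))$.
\item In Sections \ref{sec:const} and \ref{sec:data}, the ground field is any
algebraically closed field.
\end{enumerate}
\end{remark}

\section{Preliminary} \label{sec:pre}

Let $Y$ be a smooth projective rational surface. The lattice $\Pic(Y)$ has
signature $(1,*)$. Its {\sl positive cone} is the component of $\{x^2>0\}$
containing the ample classes. Two classes in the closed positive cone have
nonnegative product, and the product is positive if they are linearly
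independent.

The intersection matrix of the basis of a marking $\mm$ depends only on $r$
and $\varepsilon$. We may thus regard the basis as an isometry
$\phi_{\mm} : \Lambda_{\varepsilon} \to \Pic(Y)$ from one of two fixed
lattices $\Lambda_0$, $\Lambda_1$. For calculations it is convenient to put
$h:=\sigma+\frac{n}{2} f=s-\frac{\varepsilon}{2} f$. Then
\[
h^2=f^2=0, \qquad h \cdot f=1, \qquad K_Y=-2h-2f+\sum_{i=1}^r e_i.
\]
Any $x \in \Pic(Y)_\R$ is written as
\begin{equation} \label{eqn:coord}
x=ah+bf-\sum_{i=1}^r m_i e_i, \qquad
a=x \cdot f, \quad b=x \cdot h, \quad m_i=x \cdot e_i,
\end{equation}
and satisfies
\begin{equation} \label{eqn:square}
x^2=2ab-\sum_{i=1}^r m_i^2, \qquad K_Y \cdot x=-2a-2b+\sum_{i=1}^r m_i.
\end{equation}

\begin{remark} \label{rem:bases}
Only finitely many bases of markings have a given fiber class $f$. Indeed,
each $e_i$ is an effective subdivisor of one of the finitely many singular
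members of $|f|$, and $h$ is determined by $K_Y$, $f$ and the $e_i$.
\end{remark}

The next lemma is well known. We include its proof because it is the source
of all our finiteness statements.

\begin{lemma} \label{lem:wall}
Let $P$ be a rational polyhedral cone in the closed positive cone of a lattice
of signature $(1,*)$, and let $c<0$. Then only finitely many lattice vectors
$v$ with $v^2=c$ are orthogonal to some $x \in P$ with $x^2>0$.
\end{lemma}
{\it Proof}.
The orthogonal complement of a vector of positive square is negative
definite. So it suffices to find a finite set of such vectors $z$ with the
property that each $v$ is orthogonal to one of them. Let $y_1,\dots,y_t$ be
integral generators of $P$, and suppose that $v \cdot x=0$ for
$x=\sum \lambda_i y_i$ with $\lambda_i \ge 0$ and $x^2>0$. If $v \cdot y_i=0$
whenever $\lambda_i>0$, we take $z=\sum_{\lambda_i>0} y_i$.

Otherwise there are $i,j$ such that $\alpha:=v \cdot y_i$ and
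$\beta:=-v \cdot y_j$ are positive integers. Then $\gamma:=y_i \cdot y_j>0$,
and $z:=\beta y_i+\alpha y_j$ satisfies $v \cdot z=0$ and
$z^2 \ge 2\alpha\beta\gamma>0$. The Gram determinant of $(y_i,y_j,v)$ equals
\[
|c| \, (\gamma^2-y_i^2 \, y_j^2)-z^2,
\]
and it is nonnegative because of the signature. Hence $\alpha$ and $\beta$
are bounded, and $z$ lies in a finite set.
\qed

We will use two results on cones. The first is due to Looijenga
\cite[Theorem 3.8, Proposition 4.1, Application 4.14, Corollary 4.15]{Lo2}.

\begin{proposition}[\cite{Lo2}] \label{pro:Lo}
Let $V$ be a finite-dimensional real vector space with a lattice, and let
$C \subset V$ be a nonempty open convex cone containing no line. Let
$\Gamma \subset GL(V)$ preserve the lattice and $C$. Assume that
$C \subset \Gamma \cdot \Pi$ for some rational polyhedral cone
$\Pi \subset \overline{C}$. Then the following hold.
\begin{enumerate}
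\item The action of $\Gamma$ on the convex hull of the rational points of
$\overline{C}$ has a rational polyhedral fundamental domain.
\item $\Gamma$ is finitely presented.
\item Only finitely many $\gamma \in \Gamma$ satisfy
$\gamma \Pi \cap \Pi \cap C \neq \emptyset$.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{T}] \label{pro:To}
Let $(X,\Delta)$ be a complex projective klt pair of dimension two, where
$\Delta$ is an effective $\Q$-divisor and $K_X+\Delta \equiv 0$. Then there is
a rational polyhedral cone in $\Nef(X)$ whose translates under
$\Aut(X,\Delta)$ cover all nef classes of positive square.
\end{proposition}

\begin{definition} \label{def:type}
Let $\Gamma \subset O(\Pic(Y))$ preserve $\Nef(Y)$. A $\Gamma$-invariant
rational subspace $M \subset \Pic(Y)_\R$ is of {\sl finite type} under
$\Gamma$ if the set of nef classes of positive square in $M$ is nonempty and
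is covered by the $\Gamma$-translates of finitely many rational polyhedral
cones in $\Nef(Y) \cap M$.
\end{definition}

This property passes to subgroups of finite index, and to larger groups that
preserve $M$ and $\Nef(Y)$.

\begin{lemma} \label{lem:group}
If some subspace $M$ is of finite type under $\Gamma$, then $\Gamma$ is
finitely presented and has finitely many conjugacy classes of finite
subgroups.
\end{lemma}
{\it Proof}.
Let $V$ be the span of $\Nef(Y) \cap M$, and let $C$ be the interior of this
cone in $V$. Classes of positive square are dense in the cone, so $V$ is
spanned by translates of the given polyhedral cones and is rational. Since
$V^{\perp}$ is negative definite, $\Gamma \to GL(V)$ has finite kernel, and we
may replace $\Gamma$ by its image. Every class in $C$ has positive square.
Hence Proposition \ref{pro:Lo} applies to the convex hull $\Pi$ of the given
cones, and $\Gamma$ is finitely presented. By averaging, a finite subgroup
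fixes a point of $C$. After conjugation this point lies in $\Pi$, so that the
subgroup is contained in the finite set of assertion (3).
\qed

Finally, an isometry preserving the positive cone is called {\sl loxodromic}
if it has an eigenvalue $\lambda>1$. Its eigenvectors $\theta^{\pm}$ for
$\lambda^{\pm 1}$ are isotropic and span a plane of signature $(1,1)$. Every
class with finite orbit is orthogonal to this plane, and so has negative
square unless it is zero. If the isometry is induced by an automorphism, then
$\theta^{\pm}$ can be taken nef, as limits of rescaled ample classes. We use
the standard alternative for discrete groups of hyperbolic isometries: such a
group is either finitely generated and virtually abelian, or contains a free
group of rank two whose nontrivial elements are all loxodromic.

\section{Construction of Automorphisms} \label{sec:const}

In this section we show that a marked anticanonical pair can be rebuilt from
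its restriction data, one blowup at a time. For a line bundle $L$ on $Y$, we
repeatedly use the exact sequence
\begin{equation} \label{eqn:seq}
0 \longrightarrow L \otimes \cO_Y(K_Y) \longrightarrow L \longrightarrow
\rho(L) \longrightarrow 0.
\end{equation}
By Serre duality, it shows that
\begin{equation} \label{eqn:iso}
H^0(Y,L) \cong H^0(D,\rho(L)) \qquad \text{if} \quad
H^0(Y,L \otimes \cO_Y(K_Y))=H^1(Y,L^{-1})=0.
\end{equation}
In particular, every regular function on $D$ is constant.

\begin{proposition} \label{pro:auto}
Let $(Y,D)$ be an anticanonical pair, let $\mm$ and $\mm'$ be markings of the
same parity, and let $\vartheta$ be an automorphism of the scheme $D$ such
that
\begin{equation} \label{eqn:eigen}
\vartheta^* \circ \rho \circ \phi_{\mm'}=\rho \circ \phi_{\mm}.
\end{equation}
Then there is a unique $g \in \Aut(Y)$ with $g|_D=\vartheta$ and
$g^* \circ \phi_{\mm'}=\phi_{\mm}$.
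\end{proposition}
{\it Proof}.
We mark with a prime the objects attached to $\mm'$. Let $j_i : D \to Y_i$ be
the natural map, and let $j_i' : D \to Y_i'$ be $\vartheta$ followed by the
natural map. We construct successively isomorphisms $g_i : Y_i \to Y_i'$,
each lifting the previous one, such that $g_i \circ j_i=j_i'$. Then $g:=g_r$
has the required properties.

\underline{Step 1} : Let $\pi, \pi' : Y \to \PP^1$ be the two fibrations. We
have $H^0(K_Y+f)=0$ because $(K_Y+f) \cdot f<0$, and $H^1(-f)=0$ because a
general fiber is reduced and connected and $H^1(\cO_Y)=0$. By (\ref{eqn:iso}),
the map $\pi|_D$ is given by the complete linear system of $\rho(f)$. By
(\ref{eqn:eigen}), so is $\pi' \circ \vartheta$. After an automorphism of
$\PP^1$, these two maps coincide, and we denote them by $q : D \to \PP^1$.

The surface $Y_0$ is the projective bundle of quotients of
$\mathcal{E}:=\pi_* \cO_Y(s)$. The derived direct image of $\cO_Y(s+K_Y)$ on
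$Y_0$ is $\cO_{Y_0}(s+K_{Y_0})$, which has degree $-1$ on every fiber. Hence
all $R^i \pi_* \cO_Y(s+K_Y)$ vanish, and (\ref{eqn:seq}) gives
\begin{equation} \label{eqn:bundle}
\mathcal{E} \cong q_* \rho(s).
\end{equation}
Under this isomorphism, $j_0$ corresponds to the evaluation map
$q^* q_* \rho(s) \to \rho(s)$. Thus the pair $(Y_0,j_0)$ is determined by $q$
and $\rho(s)$. Likewise $(Y_0',j_0')$ is determined by $q$ and
$\vartheta^* \rho(s') \cong \rho(s)$. This yields $g_0$.

\underline{Step 2} : Suppose that $g_{i-1}$ is given. We use it to identify
$Y_{i-1}$ with $Y_{i-1}'$, and write $j:=j_{i-1}=j_{i-1}'$, $p:=p_i$ and
$p':=p_i'$. Regard $e:=e_i$ as an effective divisor, so that the ideal
$\mathcal{I}_p$ of $p$ generates $\cO_Y(-e)$. Since $e$ is the pullback of a
$(-1)$-curve, we have
\begin{equation} \label{eqn:vanish}
h^0(e)=1, \qquad H^1(e)=H^1(-e)=0,
\end{equation}
and $H^0(K_Y+e)=0$ because $(K_Y+e) \cdot f<0$. By (\ref{eqn:iso}), the space
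$H^0(D,\rho(e))$ is spanned by the restriction $t$ of the equation of $e$. The
zero set of $t$ is $j^{-1}(p)$, which is nonempty because $D \cdot e=1$. The
same statements hold for $\mm'$. We can therefore identify
$\vartheta^* \rho(e_i')$ with $\rho(e)$ in such a way that the two sections
agree. It follows that $j^{-1}(p)=j^{-1}(p')$, and so $p=p'$ and $Y_i=Y_i'$.

\underline{Step 3} : It remains to see that $j_i=j_i'$, which is not automatic
when $D$ has components over $p$. The blowup $Y_i$ is a closed subscheme of
$\PP(\mathcal{I}_p)$. So $j_i$ and $j_i'$ are determined by two surjections
\[
u, u' : j^* \mathcal{I}_p \longrightarrow \rho(-e).
\]
The composition of either one with $t : \rho(-e) \to \cO_D$ is the natural map
$j^* \mathcal{I}_p \to \cO_D$. Hence $u-u'$ takes values in
$\mathcal{K}:=\ker t=\mathcal{T}or_1^{\cO_Y}(\cO_e,\cO_D)$. Resolving $\cO_D$
by $\cO_Y(K_Y) \to \cO_Y$, we see that $\mathcal{K}$ is a subsheaf of
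$\cO_e(K_Y)$. In the exact sequence
\[
H^0(K_Y) \longrightarrow H^0(\cO_e(K_Y)) \longrightarrow H^1(K_Y-e),
\]
the left term vanishes as $Y$ is rational, and the right term vanishes by
(\ref{eqn:vanish}) and duality. So $H^0(\mathcal{K})=0$. As $\mathcal{K}$ is
supported over $p$, this means that $j_* \mathcal{K}=0$. Therefore
\[
u-u' \in \mathrm{Hom}(j^* \mathcal{I}_p,\mathcal{K})
=\mathrm{Hom}(\mathcal{I}_p,j_* \mathcal{K})=0,
\]
which completes the construction of $g_i$.

\underline{Step 4} : For uniqueness, let $g$ act trivially on $\Pic(Y)$ and on
$D$. It descends to $Y_0$ and to $\PP^1$, and is trivial on $\PP^1$ because
$q$ is surjective. An isomorphism $g^* \cO_Y(s) \cong \cO_Y(s)$ defines an
automorphism of $\mathcal{E}$ inducing $g$ on $Y_0$. Its restriction to $D$ is
an automorphism of $\rho(s)$, that is, a constant. By (\ref{eqn:bundle}) the
automorphism of $\mathcal{E}$ is a scalar, so $g=\id$.
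\qed

\begin{remark} \label{rem:eigen}
Let $D$ be a cuspidal cubic and let $\vartheta^*$ act on $\Pic^0(D) \cong \C$
by a scalar. On $K_Y^{\perp}$, condition (\ref{eqn:eigen}) then says that the
linear form $\rho$ is an eigenvector for the isometry
$\phi_{\mm} \circ \phi_{\mm'}^{-1}$. This is the relation solved in
\cite{M,U}. Below we only need $\vartheta=\id_D$.
\end{remark}

\begin{corollary} \label{cor:commute}
Let $M \subset \Pic(Y)_\R$ be a subspace containing a class of positive
square. If $\zeta \in \Aut(Y)$ preserves $D$ and acts trivially on $M$, then
$\zeta$ commutes with every $g \in \Gamma_M$.
\end{corollary}
{\it Proof}.
Both $\zeta$ and $g$ preserve the decomposition
$\Pic(Y)_\R=M \oplus M^{\perp}$, and on each summand one of them is trivial.
So their commutator acts trivially on $\Pic(Y)$. It is also trivial on $D$, as
$g|_D=\id_D$. The uniqueness in Proposition \ref{pro:auto} shows that it is
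the identity.
\qed

\section{Finiteness of Restriction Data} \label{sec:data}

The purpose of this section is to prove Theorem \ref{thm:main2}. We first
show that a nef class has small multiplicities with respect to a suitable
marking. We assume that $r \ge 1$.

\begin{definition} \label{def:reduced}
A class $x \in \Pic(Y)_\R$ is {\sl reduced} for a marking if its coordinates
(\ref{eqn:coord}) satisfy
\[
0 \le m_i \le \min \Bigl\{ \frac{a}{2}, \ b-\frac{a}{2} \Bigr\}
\qquad (i=1,\dots,r).
\]
\end{definition}

\begin{lemma} \label{lem:reduce}
Let $x \in \Pic(Y)_\R$ be nef and let $f$ be a fiber class. Then either $x$ is
reduced for some marking with fiber class $f$, or there is a fiber class $f'$
with $f \cdot f'=1$ and $x \cdot f'<x \cdot f$. In particular, if $x^2>0$,
then $x$ is reduced for some marking.
\end{lemma}
{\it Proof}.
By Remark \ref{rem:bases}, we can choose a marking with fiber class $f$ that
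minimizes $\sum m_i$. As $x$ is nef, all $m_i$ are nonnegative, and
$m_j \ge m_i$ whenever $p_i$ lies over $p_j$. So the largest multiplicity
occurs at a proper point of $Y_0$, and after reordering the blowups we may
assume that it is $m_1$. The elementary transformation at $p_1$ gives a
marking in which $e_1$ is replaced by $f-e_1$, and hence $m_1$ by $a-m_1$,
while the other $m_i$ are unchanged. By minimality, $m_1 \le a/2$.

If $x$ is not reduced, then $m_1>b-a/2$, and so $b<a$. Since
$0 \le x \cdot \sigma=b-na/2$, we have $n \le 1$. If $n=0$, the other ruling
$f':=h$ satisfies $x \cdot f'=b<a$. If $n=1$, then
$x \cdot (\sigma-e_1)<0$, so that $p_1$ is not on the negative section. We
contract this section and project the resulting plane from $p_1$. This gives
a marking with fiber class $f':=\sigma+f-e_1$, and
$x \cdot f'=a+(b-a/2)-m_1<a$. In both cases $f \cdot f'=1$.

If $x^2>0$, only finitely many integral isotropic classes $f$ have
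$x \cdot f$ in a given bounded interval. The last assertion follows by taking
a fiber class that minimizes $x \cdot f$.
\qed

\begin{lemma} \label{lem:ineq}
If $x$ is reduced and $m:=\max m_i$, then $x^2 \ge -m \, (K_Y \cdot x)$.
\end{lemma}
{\it Proof}.
From (\ref{eqn:square}) we get
\[
x^2 \ge 2ab-m \sum m_i=2 \bigl( ab-m(a+b) \bigr)-m \, (K_Y \cdot x).
\]
Note that $a,b \ge 0$. If $b \ge a$, then $m \le a/2$ gives
$2(ab-m(a+b)) \ge a(b-a) \ge 0$. If $b \le a$, then $m \le b-a/2$ gives
$2(ab-m(a+b)) \ge (a-b)(a+2b) \ge 0$.
\qed

Let $P_{\mm}$ be the set of classes in $K_Y^{\perp}$ that are reduced for
$\mm$. It is a rational polyhedral cone, and it lies in the closed positive
cone by Lemma \ref{lem:ineq}. Moreover, the cone
$P_{\varepsilon}:=\phi_{\mm}^{-1}(P_{\mm}) \subset
\Lambda_{\varepsilon} \otimes \R$ depends only on the parity of $\mm$.

For the rest of this section, let $(Y,D)$ and $M$ be as in Theorem
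\ref{thm:main2}. An element of $\ker \rho$ has degree zero on each component
of $D$. So $M$ is orthogonal to these components, and to $K_Y$. By the Hodge
index theorem $K_Y^2<0$, so that $Y$ admits markings, with $r \ge 9$. We say
that a marking $\mm$ is {\sl adapted} to $M$ if the cone
\[
\Pi_{\mm}:=P_{\mm} \cap M \cap \Nef(Y)
\]
contains a class of positive square. By Lemma \ref{lem:reduce}, the cones
$\Pi_{\mm}$ of the adapted markings cover all nef classes of positive square
in $M$.

\begin{lemma} \label{lem:poly}
If $\mm$ is adapted to $M$, then $\Pi_{\mm}$ is rational polyhedral.
\end{lemma}
{\it Proof}.
The cone $Q:=P_{\mm} \cap M$ is rational polyhedral. Its subset $Q^{\circ}$ of
classes of positive square is convex, is dense in $Q$, and contains a nef
class. Let $E$ be an irreducible curve. If $E$ is a component of $D$, or if
$E^2 \ge 0$, then $E$ is nonnegative on $Q$. Otherwise $E^2<0$ and
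$K_Y \cdot E \le 0$, so $E^2 \in \{-1,-2\}$ by adjunction. By Lemma
\ref{lem:wall}, all but finitely many of these curves have no zero on
$Q^{\circ}$. Such a curve has constant sign on $Q^{\circ}$, and the sign is
positive because $Q^{\circ}$ contains a nef class. Hence $\Pi_{\mm}$ is cut
out of $Q$ by finitely many curves.
\qed

\begin{proposition} \label{pro:finite}
The markings adapted to $M$ have only finitely many restriction data, and
their bases form finitely many orbits under $\Gamma_M$.
\end{proposition}
{\it Proof}.
Let $v_1,\dots,v_d$ be a basis of the negative definite lattice
$M^{\perp} \cap \Pic(Y)$. Since $M$ is spanned by elements of $\ker \rho$,
there is an integer $\nu \ge 1$ with
\[
\nu \cdot (M \cap \Pic(Y)) \subset \ker \rho.
\]
Define the {\sl type} of an adapted marking $\mm$ to consist of its parity
$\varepsilon$, the vectors $\phi_{\mm}^{-1}(v_j) \in \Lambda_{\varepsilon}$,
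and the reduction of $\phi_{\mm}$ modulo $\nu$. The vector
$\phi_{\mm}^{-1}(v_j)$ has square $v_j^2<0$, and since $\mm$ is adapted, it is
orthogonal to a class of positive square in $P_{\varepsilon}$. By Lemma
\ref{lem:wall}, there are only finitely many types.

Let $\mm$ and $\mm'$ have the same type. Then the isometry
$w:=\phi_{\mm} \circ \phi_{\mm'}^{-1}$ is the identity on $M^{\perp}$ and is
congruent to the identity modulo $\nu$. For $y \in \Pic(Y)$ we have
$(wy-y) \cdot v_j=y \cdot (w^{-1}v_j-v_j)=0$, and hence
\[
wy-y \in M \cap \nu \Pic(Y)=\nu \cdot (M \cap \Pic(Y)) \subset \ker \rho.
\]
Thus $\rho \circ w=\rho$, which means that $\mm$ and $\mm'$ have the same
restriction data. Proposition \ref{pro:auto} provides $g \in \Aut(Y)$ with
$g|_D=\id_D$ and $g^*=w$. This $g$ belongs to $\Gamma_M$ and carries one basis
to the other.
\qed

\noindent
{\it Proof of Theorem \ref{thm:main2}}.
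The group $\Gamma_M$ preserves $M$ and $\Nef(Y)$, and $\Pi_{\mm}$ depends only
on the basis of $\mm$. So the cones $\Pi_{\mm}$ of the adapted markings form
finitely many orbits by Proposition \ref{pro:finite}. They are rational
polyhedral by Lemma \ref{lem:poly}, and we have seen that they cover the nef
classes of positive square in $M$.
\qed

\section{Finiteness of Automorphism Groups} \label{sec:group}

In this section we deduce the remaining theorems. We begin with the cone
theorem.

\medskip \noindent
{\it Proof of Theorem \ref{thm:main1}}.
By Proposition \ref{pro:Lo}, it is enough to find finitely many rational
polyhedral cones in $\Nef(Z)$ whose translates under $\Aut(Z)$ cover the ample
cone. Let $\widetilde{Z} \to Z$ be the index one cover and $\mu$ its cyclic
Galois group, so that $\widetilde{Z}$ is normal and $K_{\widetilde{Z}} \sim 0$
(see \cite[Section 5.2]{KM}). On the minimal resolution
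$Y \to \widetilde{Z}$, a generating $2$-form has divisor $-D$, where $D$ is
effective, exceptional and $\mu$-invariant. If $D=0$, then $\widetilde{Z}$ is
canonical, so $Z$ is klt by \cite[Proposition 5.20]{KM}, and Proposition
\ref{pro:To} applies. So assume that $D \neq 0$. Then $Y$ is birationally
ruled. Pullback identifies $N^1(Z)_\R$ with a rational subspace
$M \subset N^1(Y)_\R$, and $\Nef(Z)$ with $\Nef(Y) \cap M$.

Suppose first that $Y$ is rational. The image of $D$ in $Z$ is finite, so
every line bundle coming from $Z$ is trivial on $D$. Thus Theorem
\ref{thm:main2} applies to $M$, and we only need to check that $\Gamma_M$ acts
on $Z$. The exceptional curves of $Y \to \widetilde{Z}$ are negative curves
with classes in $M^{\perp}$. So $\Gamma_M$ preserves each of them and acts on
$\widetilde{Z}$. It commutes with $\mu$ by Corollary \ref{cor:commute}, and
hence acts on $Z=\widetilde{Z}/\mu$.

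Suppose next that $Y$ is ruled over a curve of genus $\gamma \ge 1$. We claim
that a class $x \in M$ is nef as soon as it is nonnegative on all components
of the fibers. These components have finitely many numerical classes, so the
claim shows that $\Nef(Z)$ itself is rational polyhedral. Write $Y$ as a
blowup of a $\PP^1$-bundle, with fiber class $f$ and exceptional classes
$e_i$, and define $h$ by $K_Y \equiv -2h+(2\gamma-2)f+\sum e_i$. Then $h^2=0$,
$h \cdot f=1$ and $h \cdot e_i=0$, so we can write $x$ as in
(\ref{eqn:coord}). As $e_i$ and $f-e_i$ are effective and vertical, we have
$0 \le m_i \le a$. The relation $K_Y \cdot x=0$ reads
$2b=(2\gamma-2)a+\sum m_i$. Therefore $b \ge 0$ and
\[
x^2=(2\gamma-2)a^2+\sum m_i(a-m_i) \ge 0,
\]
so $x$ lies in the closed positive cone. It vanishes on the components of $D$.
Any other horizontal curve $E$ has $p_a(E) \ge 1$ and $K_Y \cdot E \le 0$,
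whence $E^2 \ge 0$ and $x \cdot E \ge 0$. This proves the claim and the
theorem.
\qed

In Theorem \ref{thm:main0}, no subspace $M$ is given in advance. We obtain one
from the dynamics by means of two lemmas, which hold in any characteristic.

\begin{lemma} \label{lem:zariski}
Let $X$ be a rational surface with a loxodromic automorphism, and assume that
$-K_X$ is pseudo-effective. Then there is a unique effective $\Q$-divisor
$\Delta \equiv -K_X$. Its components have negative definite intersection
matrix, and their orthogonal complement $\Delta^{\perp} \subset \Pic(X)_\R$
contains the eigenvectors $\theta^{\pm}$ of every loxodromic automorphism.
\end{lemma}
{\it Proof}.
Let $\Delta$ be the negative part of the Zariski decomposition of $-K_X$ (see
\cite{F}). It is an effective $\Q$-divisor with negative definite support. The
positive part is a nef class fixed by a loxodromic isometry, so it is zero. If
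$\Delta' \equiv \Delta$ is effective, write $\Delta'-\Delta=A-B$, where $A$
and $B$ are effective without common components. Then $B$ is supported on
$\Delta$ and $B^2=A \cdot B \ge 0$. Hence $B=0$, and then $A=0$. By this
uniqueness, the components of $\Delta$ have finite orbits under $\Aut(X)$,
which gives the last assertion.
\qed

\begin{lemma} \label{lem:big}
Let $(Y,D)$ be an anticanonical pair, and let $U \subset \Pic(Y)_\R$ be a
rational subspace orthogonal to all components of $D$. Let
$g_1,g_2 \in \Aut(Y)$ preserve $D$ and $U$. Assume that for every $n \ge 1$,
the commutator $[g_1^n,g_2^n]$ is loxodromic with $\theta^{\pm} \in U$. Then
the span $M$ of $U \cap \ker \rho$ contains a nef class of positive square.
\end{lemma}
{\it Proof}.
The line bundles of degree zero on every component of $D$ form a smooth
connected algebraic group $\Pic^0(D)$ with Lie algebra $H^1(\cO_D)$ (see
\cite[Sections 8.4 and 9.2]{BLR}). By (\ref{eqn:seq}), we have
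$H^1(\cO_D) \cong H^2(K_Y)$, so this group has dimension one. Its automorphism
group is therefore finite or, for the additive group, commutative. Hence, for
some $n$, the element $g:=[g_1^n,g_2^n]$ acts trivially on $\Pic^0(D)$.

For an integral class $y \in U$, we have $\rho(y) \in \Pic^0(D)$ and so
$\rho(g^*y-y)=0$. It follows that $(g^*-\id)U \subset M$. In particular, $M$
contains the eigenvectors $\theta^{\pm}$ of $g^*$, and $\theta^++\theta^-$ is
the required class.
\qed

Now let $X$ be a complex surface as in Lemma \ref{lem:zariski}. Put
$G:=\Aut(X)$, and let $\widehat{G}$ be the group of all holomorphic and
antiholomorphic automorphisms of $X$. It acts on $\Pic(X)$ by pullback of
divisors, and preserves the intersection form, the nef cone and $\Delta$.
Assuming that $(X,\Delta)$ is {\sl not} klt, we attach to $X$ an anticanonical
pair.

Let $\ell \ge 1$ be the least integer such that $\ell \Delta$ is integral. As
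numerical and linear equivalence agree on $X$, there is a rational
$\ell$-canonical form $\omega$ with divisor $-\ell \Delta$, unique up to a
constant. Taking an $\ell$-th root of $\omega$ defines a normal cyclic cover
$X' \to X$, with Galois group $\mu$, carrying a rational $2$-form $\Omega$
with $\Omega^{\ell}=\omega$. This cover is irreducible by the minimality of
$\ell$, and is \'etale outside $\Delta$. Let $X''$ be its minimal resolution.
The curves of $X''$ lying over $\Delta$ are orthogonal to the pullback of
$\theta^++\theta^-$, so they form a negative definite configuration. In
particular, the $(-1)$-curves among them are pairwise disjoint. We contract
all of these, and repeat until the configuration contains no $(-1)$-curve. Let
$Y$ be the resulting smooth surface and $\mathcal{C}$ the remaining
configuration. Every step is canonical, so each element of $\widehat{G}$ lifts
to $Y$, and the lifts preserve $\mathcal{C}$.

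The divisor of $\Omega$ on $Y$ is supported on $\mathcal{C}$, and has
nonnegative degree on each curve of $\mathcal{C}$. By negative definiteness it
equals $-D$ with $D$ effective. For a divisorial valuation $v$ of $\C(X)$ and
a divisorial valuation $\widetilde{v}$ of $\C(Y)$ above it, put
\[
A(v):=1+\frac{1}{\ell} \, \mathrm{ord}_v \, \omega, \qquad
A(\widetilde{v}):=1+\mathrm{ord}_{\widetilde{v}} \, \Omega.
\]
These are the log discrepancies of $(X,\Delta)$ and $(Y,D)$. The ramification
formula gives
\begin{equation} \label{eqn:ram}
A(\widetilde{v})=e(\widetilde{v}/v) \cdot A(v),
\end{equation}
where $e(\widetilde{v}/v)$ is the ramification index. Since $(X,\Delta)$ is
not klt, some $A(v)$ is at most $0$, and thus $D \neq 0$. Hence $Y$ is
birationally ruled.

The pullback to $X''$ of a class in $\Delta^{\perp}$ is orthogonal to all
contracted curves, and so comes from $Y$. This defines a linear injection
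\[
\psi : \Delta^{\perp} \longrightarrow N^1(Y)_\R
\]
over $\Q$, which multiplies the intersection form by $\ell$ and commutes with
the lifts. A class $y$ is nef if and only if $\psi(y)$ is nef. The image of
$\psi$ is orthogonal to $\mathcal{C}$ and is fixed pointwise by $\mu$. In
particular, loxodromic automorphisms of $X$ lift to loxodromic automorphisms
of $Y$. On an irrational ruled surface every automorphism fixes the fiber
class, so $Y$ is rational. Thus $(Y,D)$ is an anticanonical pair. Let $M$ be
the span of $\psi(\Delta^{\perp}) \cap \ker \rho$.

\begin{proposition} \label{pro:descent}
If $M$ contains a class of positive square, then the elements of $\Gamma_M$
that are lifts of automorphisms of $X$ form a subgroup of finite index.
\end{proposition}

We prove this proposition in Section \ref{sec:proof}. Granting it, we can
finish the proofs of the theorems.

\medskip \noindent
{\it Proof of Theorem \ref{thm:main0}}.
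We first show that $\widehat{G}^*$ and its subgroup $G^*$, of index at most
two, are finitely presented and have finitely many conjugacy classes of finite
subgroups. This holds for finitely generated virtually abelian groups. We may
therefore assume that $g_1,g_2 \in G$ generate in $G^*$ a free group of rank
two whose nontrivial elements are loxodromic. Let $\Delta$ be as in Lemma
\ref{lem:zariski}. By Lemma \ref{lem:group}, it suffices to find a
$\widehat{G}$-invariant subspace of finite type under $G^*$.

If $(X,\Delta)$ is klt, then $\Pic(X)_\R$ is such a subspace by Proposition
\ref{pro:To}. Otherwise, let $(Y,D)$, $\psi$ and $M$ be as above. Lemma
\ref{lem:big}, applied to $U=\psi(\Delta^{\perp})$ and to lifts of $g_1$ and
$g_2$, shows that $M$ contains a nef class of positive square. By Theorem
\ref{thm:main2}, $M$ is of finite type under $\Gamma_M^*$. By Proposition
\ref{pro:descent}, $\psi^{-1}(M)$ is then of finite type under $G^*$. It is
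$\widehat{G}$-invariant, because all lifts preserve $D$ and hence $\ker \rho$.

The kernel $G_0$ of $G \to G^*$ fixes a very ample class, so it is a linear
algebraic group. Thus $G/\Aut^0(X) \to G^*$ has finite kernel, and the first
assertion of the theorem follows.

The real forms of $X$ correspond to the $G$-conjugacy classes of
antiholomorphic involutions of $X$. By what we have shown, the images of these
involutions in $\widehat{G}^*$ fall into finitely many $G^*$-conjugacy
classes. Fix one involution $\iota$. Those with the same image have the form
$g \circ \iota$ with $g \in G_0$. Their $G_0$-conjugacy classes form the set
$H^1(\mathrm{Gal}(\C/\R),G_0)$, for the real structure on $G_0$ defined by
$\iota$. This set is finite for every real linear algebraic group, by a
theorem of Borel and Serre \cite{BS}. Hence $X$ has finitely many real forms.
\qed

\noindent
{\it Proof of Theorem \ref{thm:main3}}.
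As above, it suffices to treat $G^*$, where $G=\Aut(X)$.

For assertion (1), we may again assume that there are $g_1,g_2$ as in the
previous proof. By Lemma \ref{lem:zariski}, the unique member $D$ of $|-K_X|$
is $\Delta$. The span of $\Delta^{\perp} \cap \ker \rho$ is $G$-invariant, and
it is of finite type under $G^*$ by Lemma \ref{lem:big} and Theorem
\ref{thm:main2}. Lemma \ref{lem:group} now applies.

For assertion (2), we may assume that $X$ has markings with $r \ge 1$, since
otherwise $G^*$ is finite. Consider the graph whose vertices are the fiber
classes, where $f$ and $f'$ are joined if $f \cdot f'=1$. By Remark
\ref{rem:bases}, $G^*$ acts on it with finite vertex stabilizers. So $G^*$ is
finitely generated if the graph is connected and locally finite, and has
finitely many orbits of vertices. We may assume that there is more than one
vertex.

Let $x$ and $f$ be distinct fiber classes, so that $a=x \cdot f>0$. If $x$
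were reduced for a marking with fiber class $f$, then Lemma \ref{lem:ineq}
would give $0=x^2 \ge 2m$. Then $m=0$ and $x^2=2ab \ge a^2>0$, which is absurd.
By Lemma \ref{lem:reduce}, $f$ has a neighbor $f'$ with
$x \cdot f'<x \cdot f$. By induction on $x \cdot f$, the graph is connected.

Next fix a marking with fiber class $f$, and write a neighbor $f'$ of $f$ as
in (\ref{eqn:coord}). Then $a=1$, $m_i \in \{0,1\}$ and
$2b=\sum m_i^2 \le r$. So $f$ has finitely many neighbors. Moreover
$0 \le f' \cdot \sigma=b-n/2$, so that $n \le r$ for every marking.

Finally, choose a finite field $\mathbb{F}_q$ over which one marking is
defined. This gives a model of $X$ over $\mathbb{F}_q$ to which all line
bundles descend. Every marking is then defined over $\mathbb{F}_q$, because
its exceptional divisors are the unique effective divisors in their classes
and its fibration is given by $|f|$. There are only finitely many sequences of
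$r$ blowups of $\mathbb{F}_q$-rational points on the Hirzebruch surfaces with
$n \le r$. Two markings described by the same sequence differ by an
automorphism of $X$. Hence there are finitely many orbits of vertices.
\qed

The following example shows that large groups do occur beyond the log
canonical case.

\begin{example} \label{ex:cusp}
For a blowup of $\PP^2$ at ten points, the lattice $K^{\perp}$ is the
orthogonal sum of the even unimodular plane of signature $(1,1)$ and
$E_8(-1)$. Let $L$ be the primitive sublattice spanned by a vector of square
$4$ in the plane and by the vectors $(1,1,1,1,0,0,0,0)$ and
$(1,-1,0,0,1,1,0,0)$ of $E_8(-1)$. Its form is $\mathrm{diag}(4,-4,-4)$.
Choose a homomorphism $\varphi : K^{\perp} \to \C$ with kernel $L$, and extend
it $\Q$-linearly so that it vanishes on the class of a line. Let $t_i$ be its
value on the $i$-th exceptional class. The $t_i$ are distinct, since $L$ has
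no vector of square $-2$. Let $X$ be the blowup of the points $[t_i:t_i^3:1]$
of the cuspidal cubic $yz^2=x^3$, and let $D$ be the strict transform of the
cubic. Then $\ker \rho=L$. As $D^2=-1$, the curve $D$ is the only effective
$\Q$-divisor numerically equivalent to $-K_X$, and $(X,D)$ is not log
canonical.

There is no $(-2)$-curve on $X$, as its class would lie in $L$. For a
$(-1)$-curve $E$, the class $E+D$ is effective and isotropic. Hence every $x$
in the positive cone of $M:=L_\R$ satisfies $x \cdot E=x \cdot (E+D) \ge 0$,
and is nef. By Theorem \ref{thm:main2}, $\Aut(X)$ acts on the hyperbolic plane
of $M$ as a Fuchsian group of finite covolume.
\end{example}

\section{Proof of Descent} \label{sec:proof}

It remains to prove Proposition \ref{pro:descent}. The difficulty is that some
curves over $\Delta$ were contracted in passing to $Y$, and an automorphism of
$Y$ might move the corresponding valuations. The condition $g|_D=\id_D$, taken
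in the sense of schemes, limits this motion.

\begin{lemma} \label{lem:fix}
Let $g \in \Aut(Y)$ satisfy $g|_D=\id_D$. Then $g$ fixes every divisorial
valuation $\widetilde{v}$ with $A(\widetilde{v}) \le 0$ and acts trivially on
its residue field.
\end{lemma}
{\it Proof}.
By repeatedly blowing up the center of $\widetilde{v}$, we reach after
finitely many steps a surface on which the center is a curve
\cite[Lemma 2.45]{KM}. We argue by induction on the number of steps. Since
$\Omega$ has a pole along $\widetilde{v}$, the center lies in $D$. If it is a
curve, the assertion is clear. If it is a point $p$, then $g$ lifts to the
blowup $\pi$ of $p$. There $\Omega$ has the effective polar divisor
$D':=\pi^*D-E$, where $E$ is the exceptional curve, and it suffices to show
that the lift is the identity on $D'$.

This has to be checked only at the points of $D' \cap E$. Let $(x,y)$ be local
coordinates at $p$ such that a given point of $D' \cap E$ lies in the chart
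$(x,u)$, where $u=y/x$. Let $t$ be an equation of $D$, so that $t':=t/x$ is an
equation of $D'$. By assumption $g^*x=x+t\xi$ and $g^*y=y+t\eta$, with $\xi$
and $\eta$ regular at $p$. Therefore
\[
g^*x=x(1+t'\xi) \equiv x, \qquad
g^*u=\frac{u+t'\eta}{1+t'\xi} \equiv u \qquad (\mathrm{mod}~t'),
\]
as required.
\qed

\noindent
{\it Proof of Proposition \ref{pro:descent}}.
The group $\mu$ preserves $D$ and acts trivially on $M$. By Corollary
\ref{cor:commute}, it commutes with $\Gamma_M$. So $\Gamma_M$ acts regularly
on $Y/\mu$ and birationally on $X$, multiplying $\omega$ by constants. It
preserves each curve of $\mathcal{C}$, as these are negative curves with
classes in $M^{\perp}$. The curves of $X$ not contained in $\Delta$ correspond
to the $\mu$-orbits of curves of $Y$ not in $\mathcal{C}$. Hence $\Gamma_M$
permutes the valuations defined by these curves.

We claim that the valuation $v$ of each component of $\Delta$ has a finite
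orbit. The claim implies the proposition. Indeed, a subgroup of finite index
then fixes all these $v$, and so permutes the valuations of all curves of $X$.
Its elements and their inverses contract no curve of $X$, and are therefore
automorphisms.

To prove the claim, note that $A(v)<1$. Consider a smooth projective model $W$
of $\C(X)$ on which a subgroup $\Gamma \subset \Gamma_M$ of finite index acts
regularly. The minimal resolution of $Y/\mu$ is such a model. The divisor
$\Delta_W:=-\frac{1}{\ell} \, \mathrm{div}_W(\omega)$ is $\Gamma$-invariant.
If the center of $v$ on $W$ is a curve, then it is a component of $\Delta_W$,
and the claim holds. Suppose that the center is a point $p$. We show that $p$
has a finite orbit.

If $p$ lies on a component of $\Delta_W$ with coefficient at least $1$, then
this component is fixed pointwise by (\ref{eqn:ram}) and Lemma \ref{lem:fix}.
If $p$ is a singular point of the support of $\Delta_W$, then it belongs to a
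finite invariant set. In the remaining case, there are local coordinates
$(x,y)$ at $p$ in which $\Delta_W=c \cdot \{x=0\}$ with $c<1$, where $c$ may
be zero or negative. The form $dx \wedge dy/(xy)$ has at most a simple pole
along any divisorial valuation. It follows that
\[
A(v) \ge (1-c) \, v(x)+v(y)>1,
\]
so this case does not occur.

We now replace $\Gamma$ by the stabilizer of $p$, and $W$ by its blowup at
$p$. After finitely many such steps the center of $v$ is a curve. This proves
the claim and the proposition.
\qed

\end{document}
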